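# Serre's bounded defect problem in genus three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over every finite field there is a curve of genus 3 whose number of points is within 72 of the Hasse–Weil–Serre bound. This answers a question of Serre in genus 3. We also prove the conjecture that superspecial hyperelliptic curves of genus 3 exist in every characteristic $p\ge7$. Both results come from a modular curve of level 6 that parametrizes hyperelliptic Jacobians isogenous to the cube of an elliptic curve.

## 1. Introduction

Let $N_q(g)$ be the largest number of rational points on a smooth, projective, geometrically irreducible curve of genus $g$ over $\mathbb F_q$. Let $p$ be the characteristic, and put $m=\lfloor2\sqrt q\rfloor$. The Hasse–Weil–Serre bound is $N_q(g)\le q+1+gm$. In his 1985 lectures, Serre asked whether the *defect* $q+1+gm-N_q(g)$ is bounded when $g$ is fixed and $q$ varies [Se, §4.3]. It is bounded for $g\le2$.

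### Previous results in genus 3

- Lauter, with an appendix by Serre [La], showed that some curve is within 3 of either the upper or the lower bound. The method does not decide which. A principally polarized abelian threefold may be only the quadratic twist of a Jacobian; this is *Serre's obstruction*.
- The defect is bounded in characteristic 3 by Auer and Top [AT], and in characteristic 2 by the constructions of Nart and Ritzenthaler [NR]. Mestre [Me] has further results in characteristics 3 and 7.
- Ibukiyama [Ib] showed that the defect is 0 for $q=p^{2e}$ with $p$ and $e$ odd.
- For general $q$, Bergström, Howe, Lorenzo García and Ritzenthaler [BHLR] give $N_q(3)\ge q+1+(6-o(1))\sqrt q$ and $N_q(3)>q+1+4\sqrt q-32$.

### New results

**Theorem 1.** For every prime power $q$,
$$N_q(3)\ \ge\ q+1+3\lfloor2\sqrt q\rfloor-72.$$
If $q$ is prime, 72 may be replaced by 36. If $p\ge5$, these inequalities hold already among hyperelliptic curves.

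**Theorem 2.** The primes $p$ with $N_p(3)=p+1+3\lfloor2\sqrt p\rfloor$ have lower density at least $11/72$.

**Theorem 3.** For every prime $p\ge7$ there is a hyperelliptic curve of genus 3 over $\mathbb F_{p^2}$ with $p^2+1+6p$ points. It is superspecial. Moreover, $N_q(3)=q+1+6\sqrt q$ for every even power $q$ of $p$.

Superspecial hyperelliptic curves of genus 3 were known for $p$ in certain congruence classes, including $p\equiv3\pmod4$ with $p\ge7$ [Oo]. Ohashi, Onuki, Kudo, Yoshizumi and Nuida [OOKYN] verified their existence for $7\le p<10000$ and conjectured it for all $p\ge7$. Theorem 3 proves this conjecture.

### Method

Kaplan and Petrow [KP], building on Deuring, Waterhouse and Schoof, count elliptic curves with prescribed torsion one isogeny class at a time. The count for trace $t$ is a combination of class numbers, subject to congruence conditions on $t$. They sum over $t$ and compare with the trace formula.

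We use the same principle for a single $t$. A level structure costs only a congruence condition, even at the very end of the Hasse interval, where equidistribution estimates give nothing.

To apply it, we need genus 3 curves with Jacobian isogenous to $E^3$ that depend only on a level structure on $E$. The quartics of [AT] have Jacobian isogenous to the cube of the Legendre curve $E_\lambda$ twisted by $\lambda+3$. Outside characteristic 3, this twist is not governed by a level structure. We construct a *hyperelliptic* family instead, for which Serre's obstruction is absent. Its existence rests on the theta identity in §2.

### A conflict with the literature

Over $\mathbb C$, our family is a non-complete Shimura curve of torus rank 3, generically contained in the hyperelliptic locus. It therefore contradicts the torus rank 3 case of a theorem of Grushevsky and Möller [GM, Theorem 1.2].

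Their method tests the lowest order terms of theta constants at the boundary. For our family the lowest order coefficient is $2(1+\omega+\omega^2)=0$, where $\omega=e^{2\pi i/3}$, and Proposition 4 shows that all higher coefficients vanish too. I have not identified the step in [GM] that misses this case. Nothing from [GM] is used here, and §7 gives an independent numerical check.

## 2. A theta identity

For odd $n$, put $\chi(n)=(-1)^{(n^2-1)/8}$. For $\sigma$ in the upper half-plane, write $x^r=e^{2\pi ir\sigma}$. Define
$$\Theta(\sigma)=\sum_{\substack{v\in\mathbb Z^3\\ v_2\equiv v_3\not\equiv v_1\ (2)}}\chi(v_1-v_2)\,\omega^{v_2v_3}\,x^{(3v_1^2+v_2^2+2v_3^2)/8}.$$

**Proposition 4.** $\Theta$ vanishes identically.

*Proof.* Write $f_k(\sigma)=f(k\sigma)$, and let $\eta$ be Dedekind's function. We use the classical identities
$$a=\sum_{n>0\text{ odd}}\chi(n)x^{n^2/8}=\frac{\eta_1\eta_4}{\eta_2},\qquad b=\sum_{n\in\mathbb Z}(-1)^nx^{2n^2}=\frac{\eta_2^2}{\eta_4},$$
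$$c=\sum_{n\in\mathbb Z}x^{n^2}=\frac{\eta_2^5}{\eta_1^2\eta_4^2},\qquad d=\sum_{n>0\text{ odd}}x^{n^2/4}=\frac{\eta_4^2}{\eta_2}.$$

*Step 1: reduction to eta quotients.* The symmetry $(v_2,v_3)\mapsto(-v_2,-v_3)$ lets us replace $\chi(v_1-v_2)$ by $\frac12(\chi(v_1-v_2)+\chi(v_1+v_2))$. Among $v_1,v_2$, let $n$ be the odd one and $n'$ the even one. This average equals $\chi(n)(-1)^{n'/4}$ if $4\mid n'$, and is 0 otherwise.

The symmetry $v_3\mapsto-v_3$ lets us replace $\omega^{v_2v_3}$ by its real part,
$$-\tfrac12+\tfrac32\left(\mathbf 1_{3\mid v_2}+\mathbf 1_{3\mid v_3}-\mathbf 1_{3\mid v_2}\mathbf 1_{3\mid v_3}\right).$$
Separating the terms with $v_1$ odd from those with $v_1$ even, and using $\chi(3)=-1$, we obtain
$$\Theta=2(a_3U-b_3V),\tag{1}$$
where
$$U=\tfrac12(-bc+3b_9c+3bc_9-3b_9c_9),\qquad V=ad+3a_9d-3ad_9-3a_9d_9.$$

*Step 2: modularity.* A weight 0 quotient $\prod_{k\mid36}\eta_k^{r_k}$ is $\Gamma_0(36)$-invariant if $\sum kr_k$ and $\sum(36/k)r_k$ are divisible by 24 and $\prod k^{r_k}$ is a square [On, Theorem 1.64]. The following quotients satisfy these conditions.

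| quotient | $\sum kr_k$ | $\sum(36/k)r_k$ | $\prod k^{r_k}$ |
|---|---|---|---|
| $a_9/a$ | $24$ | $-24$ | $9$ |
| $b_9/b$ | $0$ | $-24$ | $9$ |
| $c_9/c$ | $0$ | $0$ | $9$ |
| $d_9/d$ | $48$ | $0$ | $9$ |
| $b_3ad/(a_3bc)=\eta_1^3\eta_2^{-9}\eta_3^{-1}\eta_4^6\eta_6^3\eta_{12}^{-2}$ | $0$ | $0$ | $4$ |

By (1), $\Theta/(a_3bc)$ is $\Gamma_0(36)$-invariant. Hence $\Theta^{24}$ transforms with weight 36 under $\Gamma_0(36)$. It is holomorphic at the cusps, because $a,b,c,d$ are theta series. The group has index 72. So if $\Theta\ne0$, the valence formula gives
$$\operatorname{ord}_x\Theta\le\frac1{24}\cdot\frac{36\cdot72}{12}=9.$$

*Step 3: nine coefficients.* Up to $O(x^9)$, the definitions give
$$\begin{aligned}
x^{-3/8}a_3&=1-x^3,&U&=1+2x-2x^2+2x^3+2x^4+2x^6+2x^8,\\
b_3&=1-2x^6,&x^{-3/8}V&=1+2x-2x^2+x^3+2x^5+2x^6+2x^7-2x^8.
\end{aligned}$$
Thus both $a_3U$ and $b_3V$ equal
$$x^{3/8}\left(1+2x-2x^2+x^3+2x^5-2x^7+2x^8+O(x^9)\right).$$
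So $\operatorname{ord}_x\Theta\ge9+\frac38$, which forces $\Theta=0$. ∎

## 3. A family of abelian threefolds

Let $k$ be a field of characteristic not 2 or 3. A *datum* over $k$ is a tuple $(E,T_1,T_2,J)$, where

- $E$ is an elliptic curve over $k$;
- $T_1,T_2\in E(k)$ form a basis of $E[2]$;
- $J$ is a Galois-equivariant endomorphism of $E[3]$ with $J^2=-1$.

Such a $J$ has trace 0, determinant 1 and no eigenvector. The equation $J^2=-1$ has six solutions in $M_2(\mathbb F_3)$, and they form one conjugacy class of $\mathrm{SL}_2(\mathbb F_3)$.

Define $\rho\in\operatorname{End}(E[2])$ by $\rho T_1=\rho T_2=T_2$. Put
$$G_2=\{(P,Q,R)\in E[4]\times E[4]\times E[2]:\ R-2P\in\langle T_1\rangle,\ P+Q+R=\rho(2P)\},$$
$$G_3=\{(0,P,JP):P\in E[3]\}.$$
Then $G=G_2\oplus G_3$ is a Galois-stable subgroup of $E^3$ of order $32\cdot9=288$. Choose $S_i$ with $2S_i=T_i$. The group $G_2$ is generated by
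$$g_1=(S_1+T_2,-S_1,0),\qquad g_2=(S_2,-S_2,T_2),\qquad g_3=(0,T_1,T_1).$$
Indeed, the first coordinates of $g_1,g_2$ generate $E[4]$, and $g_3$ generates the kernel of the first projection.

Give $E^3$ the polarization $\operatorname{diag}(4,12,6)$. Its kernel has order $288^2$ and contains $G$. We check that $G$ is isotropic, writing $e_n$ for the Weil pairings.

On $G_2$ the commutator pairing is $e_4(P,P')\,e_4(Q,Q')^3\,e_2(R,R')$. With $\zeta=e_4(S_1,S_2)$, its values on $(g_1,g_2)$, $(g_1,g_3)$ and $(g_2,g_3)$ are $\zeta\cdot\zeta^3$, $1$ and $(-1)(-1)$. All three equal 1. On $G_3$ the pairing is $e_3(P,P')^4e_3(JP,JP')^2=1$.

The polarization therefore descends to a principal polarization on
$$A=A(E,T_1,T_2,J)=E^3/G,$$
defined over $k$ [Mu, §23].

**Proposition 5.** If $k=\mathbb C$, or $k=\overline{\mathbb F}_p$ with $p\ge5$, then the theta divisor of $A$ is singular.

*Proof.* First let $k=\mathbb C$. The map $\mathrm{SL}_2(\mathbb Z)\to\mathrm{SL}_2(\mathbb F_2)\times\mathrm{SL}_2(\mathbb F_3)$ is surjective. So we may assume that
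$$E=\mathbb C/(\mathbb Z+\tau\mathbb Z),\quad S_1=\tfrac14,\quad S_2=\tfrac\tau4,\quad J(\tfrac\tau3)=\tfrac13,\quad J(\tfrac13)=-\tfrac\tau3.$$

Let $L=\{v\in\mathbb Z^3:v_1\equiv v_2\equiv v_3\bmod2\}$. It has basis $(2,0,0),(0,0,2),(1,1,1)$. Its dual is $L^*=\mathbb Z^3+\mathbb Z(\frac12,\frac12,0)+\mathbb Z(0,\frac12,\frac12)$. Put
$$Z=\begin{pmatrix}\frac\tau4+\frac18&-\frac18&0\\[2pt]-\frac18&\frac\tau{12}+\frac18&\frac13\\[2pt]0&\frac13&\frac\tau6\end{pmatrix},\qquad\Lambda=L^*+ZL.$$

In $E^3$ we have $(\frac12,\frac12,0)=2g_1$ and $(0,\frac12,\frac12)=g_3$. Also
$$Z(2,0,0)=g_1,\qquad Z(0,0,2)=(0,\tfrac23,\tfrac\tau3),\qquad Z(1,1,1)=g_2+(0,\tfrac{1+\tau}3,\tfrac{1-\tau}3).$$
All these points lie in $G$. So $\Lambda$ is contained in the preimage of $G$ in $\mathbb C^3$. Both lattices have covolume $(\operatorname{Im}\tau)^3/288$, so they are equal.

Thus $A=\mathbb C^3/\Lambda$. Its polarization has Hermitian form $\operatorname{diag}(4,12,6)/\operatorname{Im}\tau=(\operatorname{Im}Z)^{-1}$. A theta divisor is therefore cut out by
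$$\theta(z)=\sum_{v\in(1,0,0)+L}\exp\left(\pi i\,v^{\mathsf T}Zv+2\pi i\,v^{\mathsf T}z\right).$$
This function is even, since $(2,0,0)\in L$. For odd $n$ we have $e^{\pi in^2/8}=e^{\pi i/8}\chi(n)$. Hence
$$\theta(0)=e^{\pi i/8}\,\Theta(\tau/3)=0$$
by Proposition 4. An even function that vanishes at 0 vanishes there to order at least two. So the divisor is singular.

Now let $k=\overline{\mathbb F}_p$. Lift $E$ to the Witt ring $W=W(k)$. The 12-torsion of the lift is a constant group scheme, so the datum and $G$ lift. The quotient is a principally polarized abelian scheme lifting $A$.

Since $W$ is strictly henselian, the polarization comes from a line bundle. This gives a relative theta divisor, flat and proper over $W$. Its generic fibre is singular, as we see by embedding $\operatorname{Frac}W$ in $\mathbb C$. The non-smooth locus is closed, so it meets the special fibre. ∎

## 4. Indecomposability

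Call a datum *exceptional* if, over $\bar k$, the map $J$ is the restriction of some $\alpha\in\operatorname{End}(E)$ with $\alpha^2=-7$ and $(1+\alpha)/2\in\operatorname{End}(E)$.

**Proposition 6.** If $j(E)\ne1728$ and the datum is not exceptional, then $A$ is geometrically indecomposable as a principally polarized abelian variety.

*Proof.* Work over $\bar k$. The ring $\operatorname{End}(E)$ need not be commutative. Since $j(E)\ne1728$, the group $\operatorname{Aut}(E)$ is cyclic of order 2 or 6. This has two consequences.

- **(a)** No automorphism of $E$ has trace divisible by 3.
- **(b)** If isogenies $\psi,\psi':E\to F$ of degree 2 agree on $E[2]$, then $\psi\ne-\psi'J$ on $E[3]$.

To see (b), note that $\hat\psi'\psi$ has degree 4 and kills $E[2]$, so it is twice an automorphism. By (a), it cannot act as $-2J$ on $E[3]$.

Suppose $A$ is decomposable. Then it has a principally polarized elliptic factor $F$. Write the composite $E^3\to A\to F$ as $(\psi_1,\psi_2,\psi_3)$, and put $n_i=\deg\psi_i$. The inverse of the polarization of $E^3$ pushes forward to that of $A$, and then to that of $F$. This says that $n_1/4+n_2/12+n_3/6=1$, that is,
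$$3n_1+n_2+2n_3=12.\tag{2}$$

The composite kills $2g_1=(T_1,T_1,0)$ and $2g_2=(T_2,T_2,0)$. So $\psi_1$ and $\psi_2$ agree on $E[2]$. Hence there are $\gamma,\delta\in\operatorname{Hom}(E,F)$ with
$$\psi_1=\gamma+\delta,\qquad\psi_2=\gamma-\delta,\qquad\deg\gamma+\deg\delta=\tfrac12(n_1+n_2).$$
The composite also kills $g_1,g_2,g_3$ and $G_3$. This gives
$$\delta T_1=\psi_1T_2,\qquad\delta T_2=\psi_3T_2,\qquad\psi_1T_1=\psi_2T_1=\psi_3T_1,\tag{3}$$
$$\psi_2=-\psi_3J\quad\text{on }E[3].\tag{4}$$

Suppose that one of $\psi_2,\psi_3$ is zero. The other kills $E[3]$ and $T_1$, so its degree is divisible by 18. By (2) it is zero too. Then $n_1=4$ and $\psi_1=2\delta$, with $\delta$ an isomorphism. But (3) gives $\delta T_1=0$, a contradiction.

Suppose that $\psi_1=0$. Then $\psi_2=-2\delta$ and $\delta T_1=0$, so $8\mid n_2$. Hence $(n_2,n_3)=(8,2)$. The maps $\delta$ and $\psi_3$ have degree 2, and they agree on $E[2]$ by (3). On $E[3]$ we have $\delta=\psi_2=-\psi_3J$. This contradicts (b).

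So all $n_i$ are positive, and (2) leaves seven possibilities for $(n_1,n_2,n_3)$.

**Case $(3,1,1)$.** The automorphism $\psi_3^{-1}\psi_2$ acts as $-J$ on $E[3]$, contradicting (a).

**Case $(2,2,2)$.** If $\gamma$ and $\delta$ are both isomorphisms, then $\deg(\gamma+\delta)=2$ forces $\operatorname{tr}(\gamma^{-1}\delta)=0$, contradicting (a). So $\delta=0$ or $\delta=\psi_1$. In either case (3) shows that $\psi_2$ and $\psi_3$ agree on $E[2]$. Then (4) contradicts (b).

**Case $(2,4,1)$.** Identify $F$ with $E$ so that $\psi_3=1$. The endomorphism $\psi_2$ has even degree and fixes $T_1$, so its trace is odd. By (4) the trace is divisible by 3. Its absolute value is at most 4, so it is $\pm3$. Put $\alpha=2\psi_2-\operatorname{tr}\psi_2$. Then $\alpha^2=-7$, $(1+\alpha)/2\in\operatorname{End}(E)$, and $\alpha=J$ on $E[3]$. So the datum is exceptional.

In the remaining four cases $n_1=1$. Identify $F$ with $E$ so that $\psi_1=1$. Then $\psi_2=1-2\delta$. Also $\delta T_1=T_2$, so $\delta\ne0,1$, and
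$$\deg\delta+\deg(1-\delta)=\tfrac12(1+n_2).\tag{5}$$

**Case $(1,1,4)$.** Equation (5) is impossible, since both terms on the left are positive.

**Case $(1,5,2)$.** One of $\delta,1-\delta$ is an automorphism $\epsilon$ with $\deg(1-\epsilon)=2$. It has trace 0, contradicting (a).

**Case $(1,3,3)$.** Both $\delta$ and $1-\delta$ are automorphisms. So $\delta$ has order 6, and $\psi_2$ commutes with $\operatorname{Aut}(E)=\langle\delta\rangle$. By (4),
$$\ker\hat\psi_2=\psi_2E[3]=\psi_3E[3]=\ker\hat\psi_3.$$
Hence $\psi_3=\psi_2\epsilon=\epsilon\psi_2$ for some automorphism $\epsilon$, and so $\ker\psi_2=\ker\psi_3$. By (4) this line is stable under $J$. But $J$ has no eigenvector.

**Case $(1,7,1)$.** The automorphism $\psi_3$ fixes $T_1$, so $\psi_3=\pm1$. The trace of $\psi_2=1-2\delta$ is even, divisible by 3 by (4), and at most 5 in absolute value. So it is 0. Then $\alpha=\pm\psi_2$, with a suitable sign, shows that the datum is exceptional. ∎

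**Corollary 7.** Let $(E,T_1,T_2,J)$ be a non-exceptional datum over $\mathbb F_q$, with $p\ge5$ and $j(E)\ne1728$. Then there is a hyperelliptic curve of genus 3 over $\mathbb F_q$ whose Jacobian is $\mathbb F_q$-isogenous to $E^3$.

*Proof.* An indecomposable principally polarized threefold over an algebraically closed field is the Jacobian of a smooth curve $C$ [OU]. By Proposition 6, this applies to $A$ over $\overline{\mathbb F}_q$.

If $C$ were not hyperelliptic, its theta divisor would be isomorphic to the smooth surface $\operatorname{Sym}^2C$. So $C$ is hyperelliptic by Proposition 5.

Finally, a principally polarized abelian variety over $\mathbb F_q$ that is geometrically a hyperelliptic Jacobian is itself the Jacobian of a curve over $\mathbb F_q$, with no twist (Serre's appendix to [La]). ∎

## 5. Proofs of Theorems 1 and 2

We now translate the level structure into congruence conditions on the trace. The class number counts in [KP, §3] rest on the following theorem of Deuring and Waterhouse [Wa, Theorems 4.1 and 4.2]:

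> Suppose $p\nmid t$ and $t^2<4q$, and let $\pi$ be a root of $X^2+tX+q$. Every order of $\mathbb Q(\pi)$ containing $\pi$ is the endomorphism ring of an elliptic curve over $\mathbb F_q$ with Frobenius $\pi$.

These curves are ordinary, so all their geometric endomorphisms are defined over $\mathbb F_q$.

**Proposition 8.** Let $p\ge5$. Let $t$ be an integer with $p\nmid t$, $t^2<4q$ and $t\equiv q+1\pmod4$. Put $D=t^2/4-q$. Suppose that either

1. $D\equiv2\pmod3$ and $D\ne-4,-7$; or
2. $9\mid D$ and $D\ne-36$.

Then there is a hyperelliptic curve of genus 3 over $\mathbb F_q$ with Weil polynomial $(X^2+tX+q)^3$. It has $q+1+3t$ points.

*Proof.* The congruence on $t$ gives $D\equiv0,1\pmod4$. Put $n=2$ in case 1 and $n=6$ in case 2. Let $\mathcal O$ be the order of discriminant $4D/n^2$, so that $\mathbb Z[\pi]=\mathbb Z+n\mathcal O$.

Choose $E$ with Frobenius $\pi$ and $\operatorname{End}(E)=\mathcal O$. Then $\pi$ acts as a scalar on $E[n]$. In particular $E[2]$ is rational; choose any basis $T_1,T_2$. Since $\mathcal O\ne\mathbb Z[i]$, we have $j(E)\ne1728$.

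In case 1, the characteristic polynomial of $\pi$ on $E[3]$ is irreducible. So $\mathbb F_3[\pi]\cong\mathbb F_9$ contains a square root $J$ of $-1$, and $J$ commutes with Frobenius. The datum is not exceptional, since $\mathcal O$ does not have discriminant $-7$.

In case 2, all six choices of $J$ commute with Frobenius. At most two are exceptional, since $\mathcal O$ contains at most two square roots of $-7$.

In both cases Corollary 7 applies. ∎

*Proof of Theorem 1.* Any hyperelliptic curve of genus 3, or its quadratic twist, has at least $q+1$ points. So for the first assertion we may assume $m\ge25$.

Let $p\ge5$. Consider the residue class modulo 12 defined by
$$t\equiv q+1\pmod4,\qquad t\equiv q-1\pmod3.$$
Every $t$ in this class has $D\equiv t^2-q\equiv2\pmod3$. The interval $[m-24,m-1]$ contains two members of the class. They differ by 12, so one of them is prime to $p$. For this $t$ we have
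$$-4D=4q-t^2\ge2m-1>28.$$
Proposition 8 gives a hyperelliptic curve with $q+1+3t\ge q+1+3m-72$ points.

For $p=3$, the defect is at most 21 by [AT]. For $p=2$ and $q>4$, every elliptic curve $E$ of trace $\equiv1\pmod8$ has $E^3$ isogenous to the Jacobian of a curve over $\mathbb F_q$ [NR, §§3–4]. Choosing the trace in $[-m,-m+7]$ again gives defect at most 21.

Now let $q=p$ be prime. The bound with 36 is trivial if $m\le12$. If $m\ge15$, take $t\in[m-12,m-1]$ in the class above. Then $0<t<p$ and $4p-t^2>28$, so Proposition 8 applies. The remaining primes are $43,47,53$. For these take $t=8,8,10$, which give $D=-27,-31,-28$. ∎

*Proof of Theorem 2.* We apply Proposition 8 with $t=m$.

For real $c\ne0$ and real $\beta$, the sequence $c\sqrt p+\beta p$, indexed by the primes, is uniformly distributed modulo 1 ([BKMST], extending work of Vinogradov). By Weyl's criterion, $(p\bmod36,\ \sqrt p/18\bmod1)$ is equidistributed in $(\mathbb Z/36)^\times\times\mathbb R/\mathbb Z$. Hence $(p,m)$ is equidistributed in $(\mathbb Z/36)^\times\times\mathbb Z/36$.

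The condition $m\equiv p+1\pmod4$ has density $1/4$. It is independent of the conditions modulo 9, which are as follows.

- If $p\equiv2\pmod3$, we need $3\nmid m$. This allows six classes of $m$ modulo 9.
- If $p\equiv1\pmod3$, we need $3\mid m$ or $m^2\equiv4p\pmod9$. This allows five classes.

The total density is $\frac14\cdot\frac12\left(\frac69+\frac59\right)=\frac{11}{72}$. The excluded values $D=-4,-7,-36$ account for only $O(\sqrt X)$ primes up to $X$. ∎

## 6. Proof of Theorem 3

For $p=7$, take $y^2=x^7+x$. It is a quotient of the Hermitian curve $y^8=x^7+x$, so it attains the Hasse–Weil bound over $\mathbb F_{49}$.

Let $p\ge11$. There is a supersingular curve $E$ with $j(E)\ne1728$. Indeed, 1728 is ordinary if $p\equiv1\pmod4$, and otherwise there are at least two supersingular invariants.

Every supersingular curve has a model over $\mathbb F_{p^2}$ with Frobenius $-p$. Take this model of $E$. Then $E[2]$ is rational, and all six choices of $J$ are Galois-equivariant. We show that at most two of them are exceptional.

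The prime 11 splits in $\mathbb Q(\sqrt{-7})$. So for $p=11$ this field does not embed in $\operatorname{End}(E)\otimes\mathbb Q$, and no choice is exceptional.

For $p\ge13$ we use a standard commutator argument (compare [Ka]). Let $\alpha,\alpha'$ be square roots of $-7$ such that $(1+\alpha)/2$ and $(1+\alpha')/2$ are endomorphisms. The commutator of these two endomorphisms is $\kappa=(\alpha\alpha'-\alpha'\alpha)/4$. The triangle inequality for $\sqrt{\deg}$ gives
$$\deg\kappa\le(7+7)^2/16<13.$$
A commutator acts as zero on the tangent line of $E$, so $p\mid\deg\kappa$. Hence $\kappa=0$. Then $(\alpha-\alpha')(\alpha+\alpha')=0$, so $\alpha'=\pm\alpha$.

Corollary 7 now gives a hyperelliptic curve $C/\mathbb F_{p^2}$ whose Jacobian has Frobenius $-p$. It has $p^2+1+6p$ points. Like every maximal curve over $\mathbb F_{p^2}$, it is superspecial.

Over $\mathbb F_q$ with $q=p^{2e}$, the Frobenius of this Jacobian is $(-p)^e$. So $C$ or its quadratic twist has $q+1+6\sqrt q$ points. The same argument applies to the curve chosen for $p=7$. ∎

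## 7. A numerical check

This section is not used in the proofs. Matching degenerate fibres suggests the following equation for the family. I do not prove it, but it allows a test that is independent of theta functions.

Let $s^2=1-w^3$ and $M=(w+2)(4w^2+w+4)$. Put
$$B=\frac{3w(2w+1)^2}{M},\qquad c_\pm=\frac{20w^3+30w^2+15w+16\pm s(4w^2+7w+16)}{2M},$$
$$f_1=X^2+2BX+Bc_+,\qquad f_2=B(c_-X^2+2BX+B).$$
Up to quadratic twist, the curve
$$y^2=f_1f_2\big((1-s)X^2f_1-(1+s)f_2\big)$$
should have Jacobian isogenous to the cube of $y^2=(X^2-1)(X-s)$.

For $(q,w,s)=(17,7,7)$ and $(41,12,6)$, the elliptic curve has trace $\pm2$ and $\pm10$ respectively. Direct point counts on the genus 3 curves give traces $\pm6$ and $\pm30$, as predicted.
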